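\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
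\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\iSk}{\underline{\mathrm{Sk}}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}

\title{Finiteness of orbifold skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quantum symmetric pairs are coefficient systems for $\Z_2$-orbifolds, and they define skein modules of 3-manifolds with line defects. We prove that the skein modules of closed manifolds with such defects are finite dimensional, for symmetric pairs of every type. This follows from a finiteness theorem that holds for every connected reductive group, every $q$ that is not a root of unity, and all defects satisfying a growth condition. Without defects it gives Witten's finiteness conjecture in this generality. For manifolds with connected boundary we bound the growth of the skein module, and for closed defects we show that it has finite length over the skein algebra of the boundary.
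\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove a \emph{finiteness theorem} for the invariants of three-dimensional orbifolds that are built from quantum symmetric pairs.

A quantum symmetric pair is a quantum group $U_q(\g)$ with a coideal subalgebra $\cB$ deforming the fixed points of an involution \cite{Let03,Kol14}. M.~Balagovi\'c and S.~Kolb constructed its universal $K$-matrix, which solves a twisted reflection equation \cite{BK19,Kol20}. T.~Weelinck explained this structure topologically: the $K$-matrix moves a point around a $\Z_2$-orbifold singularity \cite{Wee19}. He proposed it as the start of a program of applications to low-dimensional topology, and constructed the resulting invariants of orbifold surfaces \cite{Wee20}.

The next step was taken by E.~Chen, D.~Jordan and I.~Romaidis \cite{CJR26}. In dimension three the singularities form a link, and the invariant is a vector space called the \emph{defect skein module}. It is presented by infinitely many generators and relations. They ask which defects make it finite dimensional \cite[Question 1]{CJR26}, and they prove finiteness for the symmetric pair $(\mathrm{SL}_2,\mathbb{G}_m)$. The question is already difficult for the empty link, where it is the subject of E.~Witten's finiteness conjecture \cite{GJS23}.

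We give a sufficient condition that applies to all reductive groups, and we verify it for symmetric pairs of all types, inner and outer.

\subsection{Summary of results}
Let $G$ be a connected reductive group of dimension $d>0$ and let $\cA=\Rep_q(G)$.

\begin{conv}
We work over an algebraically closed field $\kk$ of characteristic zero, and $q\in\kk^\times$ is \emph{not a root of unity}. Skein modules commute with field extensions, so this includes generic $q$.
\end{conv}

A \emph{defect} is a braided module category $\cM$ over $\cA$, possibly twisted by a diagram automorphism, with a generating object $\one_\cM$ and finite dimensional morphism spaces. We attach to it a function $h_\cM(k)$, which counts skeins of size at most $k$ in a solid torus with core labelled by $\cM$.

\begin{defn} (Definition \ref{def:hol})
A defect $\cM$ is \emph{holonomic} if $h_\cM(k)=O(k^d)$.
\end{defn}

\begin{thm}\label{intro:main} (Theorem \ref{thm:closed})
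Let $M$ be a closed oriented 3-manifold and let $T\subset M$ be a framed link labelled by holonomic defects. Then the skein module $\Sk(M,T)$ is finite dimensional. In particular, $\Sk(M)$ is finite dimensional for every $G$ and every $q$ that is not a root of unity.
\end{thm}

\begin{thm}\label{intro:hol} (Theorem \ref{thm:hol})
A semisimple defect is holonomic if the internal endomorphism algebra of $\one_\cM$ embeds in a division ring. This covers every semisimple defect that comes from a coideal subalgebra of $U_q(\g)$.
\end{thm}

\begin{cor}\label{intro:qsp} (Theorem \ref{thm:qsp})
Consider quantum symmetric pairs of any type, either at generic $q$ with specialisable parameters, or at $0<q<1$ with $*$-invariant coideal subalgebras. Closed oriented 3-manifolds with these line defects, and closed oriented $\Z_2$-orbifolds $[\widetilde M/\Z_2]$ with these coefficients, have finite dimensional skein modules. The dimension has an upper bound that depends only on $G$ and on the topology.
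\end{cor}

We deduce Theorem \ref{intro:main} from a result on manifolds with boundary. It concerns the internal skein module $\iSk(M,T)$, in which a ribbon may end on the boundary.

\begin{thm}\label{intro:boundary} (Theorems \ref{thm:growth} and \ref{thm:length})
Let $\partial M$ be connected of genus $g$, and let $T$ be a link labelled by holonomic defects. Then $\iSk(M,T)$ has growth $O(k^{gd})$, and $\Sk(M,T)$ has finite length over the skein algebra of $\partial M$.
\end{thm}

The growth estimate also allows defects that end on $\partial M$, so that the boundary is an orbifold surface.

\subsection{Skein modules and the finiteness conjecture}
S.~Gunningham, D.~Jordan and P.~Safronov treat Witten's conjecture for reductive groups at generic $q$ by means of Heegaard splittings, internal skein modules and deformation quantization modules \cite{GJS23}. For $\mathrm{SL}_2$ at generic $q$ there are proofs, with extensions to manifolds with boundary, by G.~Belletti and R.~Detcherry \cite{BD25} and by Jordan and Romaidis \cite{JR25}. In \cite[\S1]{CJR26} the conjecture is recorded as fully resolved for $\mathrm{SL}_2$.

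Chen, Jordan and Romaidis show that a quantum symmetric pair at generic $q$ defines a holonomic module over the algebra of quantum differential operators on $G$. Theorem \ref{intro:hol} is a quantitative counterpart of this, with an independent proof. To pass from holonomicity to finiteness they use \cite{JR25}, which is why their finiteness theorem is stated for $\mathrm{SL}_2$. We do not use any of these finiteness or holonomicity results. To our knowledge Corollary \ref{intro:qsp} is new in higher rank, and Theorem \ref{intro:main} is new for algebraic $q$ even without defects.

Our method is a counting argument. Split $M=H\cup H'$ into handlebodies, with the defects inside $H$. Given a basis $(v_a)$ of the skeins of size at most $k$ in $H'$, we construct skeins $u_a$ of size $O(k)$ near $\partial H'$ such that $u_a\cup v_b$ is $\delta_{ab}$ times the empty skein. If $s_1,\dots,s_t$ are skeins in $H$ that are independent in $M$, then all the skeins $s_i\cup u_a$ are independent in $H$. But skeins in $H$ and in $H'$ grow at the same polynomial rate, so $t$ is bounded.

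Several ingredients have well-known ancestors. Deducing finiteness from growth goes back to J.~Bernstein \cite{Ber72}, and \S\ref{sec:length} adapts A.~Joseph's proof of Bernstein's inequality. The loops of Lemma \ref{lem:omega} are a truncated substitute for the Kirby colour, used as in \cite{Rob95}. The pairing of Proposition \ref{prop:dual} is a form of the Yang--Mills measure \cite{BFK03}.

\subsection{Outlook: other defects}
Some hypothesis on the defects is needed, since the skein category of the annulus, used as a label, returns the skein module of the link complement \cite{CJR26}. We do not know whether every defect with finite dimensional morphism spaces is holonomic. In particular, we do not treat parameters at which a quantum symmetric pair fails to be semisimple. Nor do we treat orbifolds whose singular set has vertices.

\subsection{Organisation}
Section \ref{sec:skein} defines defects and their skein modules. Section \ref{sec:handle} contains the two results on handlebodies: an upper bound for the number of skeins, and the construction of dual skeins. In Section \ref{sec:finite} we combine them to prove Theorems \ref{intro:main} and \ref{intro:boundary}. In Section \ref{sec:qsp} we prove Theorem \ref{intro:hol} and Corollary \ref{intro:qsp}.

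\subsection*{A note to the reader}
For the theorem without defects one can take $T$ empty and $\Gamma$ trivial, and skip \S\ref{sec:defects}, \S\ref{sec:length} and Section \ref{sec:qsp}.

\section{Skein modules with defects}\label{sec:skein}

\subsection{Quantum groups}
Let $\Lambda$ be the character lattice of $G$, let $\mathcal W$ be the Weyl group, and let $\rho$ be half the sum of the positive roots. Fix a positive definite $\mathcal W$-invariant form $\Lambda\times\Lambda\to\Q$. Extend $a\mapsto q^a$ to a homomorphism $\Q\to\kk^\times$. It is injective because $q$ is not a root of unity.

Let $\cA=\Rep_q(G)$ be the category of finite dimensional type 1 modules over the quantum group, with weights in $\Lambda$. It is a semisimple ribbon category. Its simple objects $V_\lambda$ have the classical characters and non-zero quantum dimensions. We also fix a finite group $\Gamma$ acting on the based root datum and preserving the form. The action need not be faithful. It induces a strict action on $\cA$ by ribbon automorphisms.

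\begin{nota}
The symbol $\dim V$ always denotes the dimension as a vector space. Sums indexed by objects of $\cA$ run over the simple objects. The \emph{size} $|V|$ is the largest length of a weight of $V$.
\end{nota}

Size is invariant under duality and under $\Gamma$. It does not increase on passing to a summand, and $|V\otimes W|\le|V|+|W|$. By the Weyl dimension formula there is a constant $c_G>0$ with
\begin{equation}\label{eq:b}
b(k):=\sum_{|V|\le k}(\dim V)^2\;\sim\;c_G\,k^d\qquad(k\to\infty).
\end{equation}

\begin{lem}\label{lem:omega}
There is a constant $C_0$, independent of $q$, with the following property. For each $k\ge1$ there is a linear combination $\omega_k$ of simple objects of size at most $C_0k$ such that, whenever $|X|\le k$, a loop coloured $\omega_k$ around a ribbon coloured $X$ is the projection of $X$ onto its trivial isotypic component.
\end{lem}

\begin{proof}
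For $\nu\in\Lambda\otimes\Q$ define $\ev_\nu:\kk[\Lambda]\to\kk$ by $e^\mu\mapsto q^{2(\mu,\nu)}$. By the standard formula for the Hopf link, a suitably oriented loop coloured $V$ acts on $V_\lambda$ by the scalar $\ev_{\lambda+\rho}(\operatorname{ch}V)$.

Let $\Omega=\{w(\lambda+\rho): w\in\mathcal W,\ |V_\lambda|\le k\}$, and let $(\mu_i)$ be a basis of $\Lambda$. The numbers $(\mu_i,\nu)$ with $\nu\in\Omega$ are $O(k)$ and lie in a fixed cyclic subgroup of $\Q$. So they form a set $\Omega_i$ with $O(k)$ elements. Put
\[
f=\prod_i\ \prod_{a\in\Omega_i,\ a\ne(\mu_i,\rho)}\frac{e^{\mu_i}-q^{2a}}{q^{2(\mu_i,\rho)}-q^{2a}}.
\]
The denominators are non-zero. We have $\ev_\rho(f)=1$, and $\ev_\nu(f)=0$ for all other $\nu\in\Omega$. Since $w(\lambda+\rho)=\rho$ only if $w=1$ and $\lambda=0$, the element $\bar f=\sum_w w(f)$ satisfies $\ev_{\lambda+\rho}(\bar f)=\delta_{\lambda,0}$ for $|V_\lambda|\le k$.

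The weights in $\bar f$ have length at most $C_0k$, for a constant $C_0$ independent of $q$. Being $\mathcal W$-invariant, $\bar f$ is the character of a combination $\omega_k$ of simple objects of size at most $C_0k$. Encircling is natural in $X$, so the claim follows by decomposing $X$.
\end{proof}

Changing the ribbon element only changes the signs of the coefficients of $\omega_k$. Our results therefore apply to any ribbon element, including the one that gives the Kauffman bracket.

\subsection{Defects}\label{sec:defects}

\begin{defn}
Let $\tau\in\Gamma$. A \emph{$\tau$-defect} is an additive, idempotent complete right $\cA$-module category $\cM$ with finite dimensional morphism spaces, together with
\begin{enumerate}
\item an object $\one_\cM$ such that every object is a summand of some $\one_\cM\otimes W$,
\item natural isomorphisms $\kappa_{m,V}:m\otimes V\to m\otimes\tau(V)$ that make $\cM$ a $\tau$-braided module category \cite{Bro13,Kol20}.
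\end{enumerate}
\end{defn}

For $\Gamma=\Z_2$ the conditions on $\kappa$ are the axioms BP1 and BP2 of a $\Z_2$-braided pair \cite{Wee19}. Their exact form will play no role.

For $U\in\cA$ let $\Tr(U)$ be the quotient of $\bigoplus_{m\in\cM}\Hom(m\otimes U,m)$ by the relations
\begin{equation}\label{eq:trace}
f\circ a\sim a\circ(f\otimes\id_U),\qquad a:m\otimes U\to m',\quad f:m'\to m.
\end{equation}
Let $\Tr_k(U)$ be the image of the summands with $m=\one_\cM\otimes W$ and $|W|\le k$, where $W$ need not be simple.

\begin{defn}\label{def:hol}
The \emph{growth functions} of $\cM$ are
\[
h_\cM(k)=\sum_{|U|\le k}\dim U\cdot\dim\Tr_k(U),\qquad
e_\cM(k)=\sum_{|U|\le k}\dim U\cdot\dim\Hom(\one_\cM\otimes U,\one_\cM).
\]
We call $\cM$ \emph{holonomic} if $c(\cM):=\limsup_k h_\cM(k)/b(k)$ is finite.
\end{defn}

\subsection{Skein modules}
Let $M$ be a compact connected oriented 3-manifold and let $T\subset M$ be an oriented framed tangle. We fix a principal $\Gamma$-bundle on $M\setminus T$, with a section over the push-off of $T$ along its framing. Each component of $T$ then has a meridian holonomy $\tau\in\Gamma$, and we label it by a $\tau$-defect. We write $(M,T)$ for all of these data.

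A \emph{diagram} is a ribbon graph in $M\setminus T$, whose ribbons may also end on coupons placed on $T$, which they approach from the side of the framing. The preimage of the graph in the $\Gamma$-cover is coloured $\Gamma$-equivariantly by objects and morphisms of $\cA$. The segments and coupons of $T$ are labelled by objects and morphisms of the defect, the colours of adjacent ribbons being read off using the section. Endpoints of $T$ are labelled $\one_\cM$.

\begin{defn}
The \emph{skein module} $\Sk(M,T)$ is the span of the isotopy classes of diagrams, modulo the following local relations.
\begin{enumerate}
\item In a ball disjoint from $T$, lifted to the cover, we impose the Reshetikhin--Turaev relations of $\cA$.
\item Diagrams are linear in the labels of coupons on $T$, and identity coupons may be erased.
\item In a cylinder around a segment of $T$, a composite of coupons on $T$, morphisms of $\cA$ drawn on the framing side, and ribbons winding around $T$ equals one coupon labelled by the corresponding composite in $\cM$. Each winding contributes $\kappa^{\pm1}$.
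\end{enumerate}
\end{defn}

By general position, any diagram in such a ball or cylinder can be replaced by a single coupon. For trivial $\Gamma$ this is the defect skein module of \cite{CJR26}. In the twisted case we keep the bundle explicit, as in \cite{Wee20}, instead of equivariantizing $\cA$.

\begin{ex}\label{ex:orbifold}
Let $\Gamma=\Z_2$ act smoothly and faithfully on a closed connected oriented 3-manifold $\widetilde M$, preserving orientation. Then $M=\widetilde M/\Z_2$ is a manifold, the fixed points form a link $T$, and $\widetilde M$ defines a $\Z_2$-bundle on $M\setminus T$. Meridians have non-trivial holonomy. After adding a twist where necessary, any framing of $T$ therefore has a push-off that lifts to $\widetilde M$. For any such framing and lift, we call $\Sk(M,T)$ the skein module of the orbifold $[\widetilde M/\Z_2]$.
\end{ex}

A \emph{gate} is a small disc in $\partial M\setminus T$ with a section of the bundle. Given a gate, we define $\Sk(M,T;U)$ using diagrams with one ribbon of colour $U$ entering there. Following \cite{GJS23}, the \emph{internal skein module} is
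\[
\iSk(M,T)=\bigoplus_U\Sk(M,T;U)\otimes U.
\]
It is a locally finite module over the quantum group, and its invariants are $\Sk(M,T)$.

\section{Handlebodies}\label{sec:handle}

\subsection{Counting skeins}

\begin{defn}
We call $(H,T)$ \emph{standard} if $H$ is obtained from a ball $B$, which is disjoint from $T$ and carries the gate, by gluing on pieces $H_1,\dots,H_r$ along disjoint discs $E_i\subset\partial B$. Each piece is one of the following:
\begin{itemize}
\item[(a)] a solid torus disjoint from $T$,
\item[(b)] a solid torus that meets $T$ in its core,
\item[(c)] a ball that meets $T$ in a boundary-parallel arc.
\end{itemize}
\end{defn}

Fix a meridian disc $D_i$, disjoint from $E_i$, in each solid torus. The \emph{weight} of a diagram at a transverse disc is the sum of the sizes of the colours crossing it. Let $F_k\Sk(H,T;U)$ be spanned by the diagrams that have weight at most $k$ at every $E_i$ and $D_i$, and have the label $\one_\cM$ at every point $T\cap D_i$. This filtration is exhaustive, because every label is a summand of some $\one_\cM\otimes W$. It induces a filtration of $\iSk(H,T)$.

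\begin{lem}\label{lem:count}
Let $\varphi_i$ be $b$, $h_\cM$ or $e_\cM$ according as $H_i$ has type (a), (b) or (c), where $\cM$ is the defect in $H_i$. Then
\[
\dim F_k\iSk(H,T)\le\prod_{i=1}^r\varphi_i(k).
\]
Moreover, $F_k\Sk(H,T;U)=0$ if $U$ is simple and $|U|>rk$.
\end{lem}

\begin{proof}
By semisimplicity we may fuse the ribbons crossing $E_i$ into a single ribbon with simple colour $U_i$, where $|U_i|\le k$. The part of the diagram in $B$ becomes a coupon in $\Hom(U,U_1\otimes\dots\otimes U_r)$. This proves the last claim. We have
\[
\sum_U\dim U\cdot\dim\Hom(U,U_1\otimes\dots\otimes U_r)=\prod_i\dim U_i.
\]
So it suffices to show that $\sum_{|U_i|\le k}\dim U_i\cdot\dim S_i(U_i)\le\varphi_i(k)$, where $S_i(U_i)$ is the span of the parts of our diagrams in $H_i$.

In case (a), fuse the ribbons crossing $D_i$ into a simple colour $W$ with $|W|\le k$. The rest of $H_i$ is a ball, so what remains is a coupon in $\Hom(W\otimes U_i,\gamma(W))$, where $\gamma\in\Gamma$ is determined by the holonomy. Summing over $U_i$ with weights $\dim U_i$ gives at most $(\dim W)^2$. Summing over $W$ gives $b(k)$.

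In case (b), move the ribbons crossing $D_i$ to the framing side and absorb them into $T$. The label at $D_i$ becomes $m=\one_\cM\otimes W$ with $|W|\le k$. The rest of $H_i$ is a cylinder, so what remains is a coupon in $\Hom(m\otimes U_i,m)$, joined to $E_i$ by a fixed ribbon. Sliding a coupon around the core gives relation \eqref{eq:trace}. Hence $\dim S_i(U_i)\le\dim\Tr_k(U_i)$.

In case (c), the diagram becomes a coupon in $\Hom(\one_\cM\otimes U_i,\one_\cM)$.
\end{proof}

\begin{rmk}\label{rmk:collar}
Attach a collar to $\partial H$, and extend $T$, the gate and the discs $E_i,D_i$ across it. Let $\Theta$ be a fixed uncoloured ribbon graph in the collar, disjoint from $T$, with one end on the old gate and one on the new gate. Suppose that $\Theta$ meets the discs transversely in $N$ points. Then attaching any colouring of $\Theta$ by objects of size at most $j$ maps $F_k$ into $F_{k+Nj}$.
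\end{rmk}

\begin{lem}\label{lem:split}
Let $\partial M$ be non-empty and connected, of genus $g$. There is a handlebody $H'\subset M\setminus T$ of some genus $n$, meeting $\partial M$ in a disc, such that $H=\overline{M\setminus H'}$ is standard with $g+n$ solid tori.
\end{lem}

\begin{proof}
Choose a disc in $\partial M$ containing $\partial T$, and join each closed component of $T$ to it by an arc. A regular neighbourhood of the union of the disc, the arcs and $T$ is standard. Indeed, the closed components of $T$ are cores of boundary connected summands, and the other components are simultaneously boundary-parallel.

Since $M$ is connected and has non-empty boundary, it is obtained from this neighbourhood by attaching 1-handles and then some number $n$ of 2-handles, all away from $T$. After attaching the 1-handles we still have a standard handlebody. Its genus is $g+n$ by Euler characteristic. Slide the ends of the cocores of the 2-handles into a small disc in $\partial M\setminus T$, and let $H'$ be a regular neighbourhood of this disc and the cocores. Its complement is diffeomorphic to the standard handlebody just constructed.
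\end{proof}

\subsection{Dual skeins}\label{sec:dual}
Let $P$ be an oriented surface consisting of a disc $\Delta$, with centre $o$, and $n$ bands. Consider $H'=P\times[-1,1]$ with a $\Gamma$-bundle that is trivialised over $\Delta\times[-1,1]$. Let $R\subset P$ be a rose with vertex $o$ and one petal through each band. We use the ribbon graph in $H'$ formed by
\begin{enumerate}
\item the roses $R_0=R\times\{0\}$ and $R_1=R\times\{1/2\}$, oppositely oriented, with coupons at their vertices,
\item the \emph{axis} $\{o\}\times[-1,1]$, oriented upwards, which the two coupons cut into three edges,
\item for each band, a \emph{meridian} that encircles the two petals in it.
\end{enumerate}

Let $\gamma_i\in\Gamma$ be the holonomy along the $i$th band. For simple objects $W_1,\dots,W_n$ write $\mathbf W=\bigotimes_i\big(W_i^*\otimes\gamma_i(W_i)\big)$. For simple $U$ and $X$ put
\[
\cR_k(U,X)=\bigoplus_{|W_i|\le k}\Hom(U\otimes\mathbf W,X),\qquad
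\cR^\vee_k(X,U)=\bigoplus_{|W_i|\le k}\Hom(X,U\otimes\mathbf W).
\]
Since $\dim\mathbf W=\prod_i(\dim W_i)^2$, we have
\begin{equation}\label{eq:test}
\sum_X\dim X\cdot\dim\cR_k(U,X)=\dim U\cdot b(k)^n.
\end{equation}

Given $v\in\cR_k(U,X)$ and $u\in\cR_k^\vee(X,U')$, colour $R_0$ by $v$ and $R_1$ by $u$. Colour the edges of the axis by $U,X,U'$, from the bottom up, and colour each meridian by $\omega_{2k}$. We denote the resulting skein in $H'$ by $u*v$.

\begin{prop}\label{prop:dual}
If $U\not\cong U'$, then $u*v=0$. If $U=U'$, then $u*v$ is $\langle u,v\rangle$ times the axis coloured $U$, where $\langle\,,\rangle$ is a perfect pairing between $\cR_k^\vee(X,U)$ and $\cR_k(U,X)$.
\end{prop}

\begin{proof}
Let $v$ and $u$ lie in the summands indexed by $(W_i)$ and $(W_i')$. The $i$th meridian encircles $W_i\otimes (W_i')^*$, which has size at most $2k$. By Lemma \ref{lem:omega} the skein vanishes unless $W_i=W_i'$ for all $i$. In that case each meridian replaces the two ribbons through it by a non-zero multiple of a cap and a cup.

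The diagram now retracts into the ball $\Delta\times[-1,1]$. There the two coupons are joined by the middle edge of the axis and by $2n$ further ribbons, each lying in its own vertical half-plane. This diagram evaluates to a morphism $U\to U'$, which is zero if $U\not\cong U'$ and is a scalar $\langle u,v\rangle$ otherwise.

To compute the scalar, close up the axis in $S^3$. This multiplies it by the quantum dimension of $U$, which is non-zero. The closed graph is the suspension of $2n+2$ points in a sphere, with the coupons at the two poles. Using duality, regard $v$ as a morphism $\one\to Y$ and $u$ as a morphism $Y'\to\one$, where $Y$ and $Y'$ are tensor products of the colours of these edges. The graph then evaluates to $u\circ\beta\circ v$, where $\beta:Y\to Y'$ comes from a framed braid and so is invertible. Since $\cA$ is semisimple, composition $\Hom(Y,\one)\times\Hom(\one,Y)\to\kk$ is perfect. Thus $\langle\,,\rangle$ is block diagonal with perfect blocks.
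\end{proof}

\section{The finiteness theorems}\label{sec:finite}

\subsection{The growth estimate}
Let $\partial M$ be connected of genus $g$, and write $M=H\cup H'$ as in Lemma \ref{lem:split}. Identify $H'$ with $P\times[-1,1]$ so that $H'\cap\partial M$ is a small disc around $(o,-1)$. We take this disc as the gate of $M$, and place the gate of $H$ at $(o,1)$. This is possible because $\partial H\setminus T$ is connected.

Adding the axis defines maps $\Sk(H,T;U)\to\Sk(M,T;U)$. They are surjective, because a diagram can be pushed off the cocores of the 2-handles. We give $\Sk(M,T;U)$ and $\iSk(M,T)$ the image filtrations.

\begin{thm}\label{thm:growth}
Let $\cM_1,\dots,\cM_\ell$ label the closed components of $T$, and let $\cN_1,\dots,\cN_p$ label its arcs. There is a constant $C$, independent of $q$, of the bundle and of the defects, such that for all $k\ge1$
\[
b(k)^n\cdot\dim F_k\iSk(M,T)\le b(Ck)^{g+n-\ell}\prod_{i=1}^\ell h_{\cM_i}(Ck)\prod_{j=1}^p e_{\cN_j}(Ck).
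\]
In particular, if the $\cM_i$ are holonomic and $e_{\cN_j}(k)=O(k^{e_j})$, then
\[
\dim F_k\iSk(M,T)=O\big(k^{gd+e_1+\dots+e_p}\big).
\]
\end{thm}

\begin{proof}
Let $H_0'\subset H'$ be a thin regular neighbourhood of the union of $R_0$, the lowest edge of the axis and the gate of $M$. The region between $H_0'$ and $H$ is a collar on $H\cap H'$. So $H^+=\overline{M\setminus H_0'}$ is $H$ with a collar attached. The middle edge of the axis crosses $\partial H_0'$ once, and we choose the product structure of the collar so that this point is the gate of $H^+$. Let $\Theta$ be the part of the graph of \S\ref{sec:dual} that lies outside $H_0'$. It is contained in the collar, and it does not depend on $k$.

For each simple $U$, choose elements $s_{U,i}\in F_k\Sk(H,T;U)$ whose images $\bar s_{U,i}$ form a basis of $F_k\Sk(M,T;U)$. By Lemma \ref{lem:count} only objects with $|U|\le rk$ occur. Now fix a simple object $X$. For each $U$, choose bases $(v_{U,a})$ of $\cR_k(U,X)$ and $(u_{U,a})$ of $\cR_k^\vee(X,U)$ that are dual under the pairing of Proposition \ref{prop:dual}. Colour $\Theta$ using $u_{U,a}$ and $\omega_{2k}$, and attach it to $s_{U,i}$. This gives skeins
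\[
z_{U,i,a}\in\Sk(H^+,T;X).
\]

We claim that they are linearly independent. Gluing in $H_0'$, coloured by $v_{U',a'}$, defines a linear map $\Sk(H^+,T;X)\to\Sk(M,T;U')$. It sends $z_{U,i,a}$ to the union of $s_{U,i}$ and $u_{U,a}*v_{U',a'}$. By Proposition \ref{prop:dual} this is $\bar s_{U,i}$ if $(U,a)=(U',a')$, and is zero otherwise. The $\bar s_{U,i}$ are independent for each $U$, so the claim follows.

Next we bound their degree. The petals of $R_1$ have size at most $k$, and the meridians have size at most $2C_0k$. Also $|U|\le rk$, and $|X|\le(r+2n)k$ whenever $\cR_k(U,X)\ne0$. By Remark \ref{rmk:collar}, all the $z_{U,i,a}$ lie in $F_{Ck}$, for a constant $C$ that depends only on $C_0$, $r$, $n$ and $\Theta$. Therefore
\[
\sum_U\dim F_k\Sk(M,T;U)\cdot\dim\cR_k(U,X)\le\dim F_{Ck}\Sk(H^+,T;X).
\]
Multiply by $\dim X$ and sum over $X$. By \eqref{eq:test} we obtain
\[
b(k)^n\cdot\dim F_k\iSk(M,T)\le\dim F_{Ck}\iSk(H^+,T).
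\]
Lemma \ref{lem:count} now gives the first assertion, and the second follows from \eqref{eq:b}.
\end{proof}

\subsection{Closed manifolds}

\begin{thm}\label{thm:closed}
Let $M$ be closed and let $T$ be labelled by holonomic defects $\cM_1,\dots,\cM_\ell$. Then
\[
\dim\Sk(M,T)\le C^{nd}\prod_{i=1}^\ell c(\cM_i)<\infty,
\]
where $C$ and $n$ are independent of $q$, of the bundle and of the defects.
\end{thm}

\begin{proof}
Let $M^\circ$ be the complement of a small open ball disjoint from $T$. Then $\Sk(M,T)$ is a quotient of the summand $\Sk(M^\circ,T;\one)$ of $\iSk(M^\circ,T)$. Theorem \ref{thm:growth} with $g=p=0$ gives
\[
\dim F_k\iSk(M^\circ,T)\le\Big(\frac{b(Ck)}{b(k)}\Big)^{n}\prod_{i=1}^\ell\frac{h_{\cM_i}(Ck)}{b(Ck)}.
\]
The filtration is exhaustive, and $b(Ck)/b(k)\to C^d$ by \eqref{eq:b}. Let $k\to\infty$.
\end{proof}

\subsection{Finite length}\label{sec:length}
Let $\partial M$ again be connected of genus $g$, and suppose that $T$ is a link. The surface $S=H\cap\partial M$ is $\partial M$ with a disc removed. Put $A=\iSk(S\times[-1,1])$, with the gate on $\partial S\times[-1,1]$. As in \cite[\S2]{GJS23}, stacking diagrams and tensoring the colours at the gate makes $A$ an algebra and $\iSk(M,T)$ an $A$-module. Both structures are equivariant for the quantum group. By an \emph{equivariant module} we mean an $A$-module with a compatible locally finite action of the quantum group, and a \emph{subobject} is a subspace stable under the quantum group.

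Write $S$ as a disc with $2g$ bands. Let $F_kA$ be spanned by the diagrams of weight at most $k$ across each band. Then $F_jA\cdot F_kA\subset F_{j+k}A$. By fusion, $F_kA$ is spanned by the colourings of the rose $R_0$ with petals of size at most $k$ and one leg at the gate. In other words, it is the image of
\[
\widetilde A_k=\bigoplus_X\cR_k(\one,X)\otimes X^*,\qquad\dim\widetilde A_k=b(k)^{2g},
\]
where we apply \S\ref{sec:dual} to the surface $S$.

\begin{lem}\label{lem:bernstein}
There is a constant $C_1$ such that $\dim(F_{C_1k}A\cdot N)\ge b(k)^g$ for every $k\ge1$ and every non-zero finite dimensional subobject $N$ of an equivariant module.
\end{lem}

\begin{proof}
We first find a constant $C_2$ such that
\begin{equation}\label{eq:simple}
1\in F_{C_2k}A\cdot J\cdot F_{C_2k}A
\end{equation}
whenever $J$ is the image of a non-zero subobject of $\widetilde A_k$. Such a subobject contains $v\otimes X^*$ for some non-zero $v\in\cR_k(\one,X)$. By Proposition \ref{prop:dual} there is $u\in\cR_k^\vee(X,\one)$ such that $u*v$ is the empty skein.

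Each meridian in $u*v$ consists of an arc above the roses, an arc below them, and two vertical arcs near $\partial S\times[-1,1]$. Slide the vertical arcs along $\partial S$ until they are next to the gate, and pull the edge coloured $X$ there as well. The diagram now has three layers, with $v$ in the middle, and their legs are joined at the gate by a morphism of $\cA$ with source $\one$. This isotopy does not depend on the colours, which have size $O(k)$. So the top and bottom layers have weights at most $C_2k$, which proves \eqref{eq:simple}.

Put $N_j=F_jA\cdot N$. The kernel of the action map $\widetilde A_k\to\Hom_\kk(N_{C_2k},N_{(C_2+1)k})$ is a subobject. If it were non-zero, then \eqref{eq:simple} would give $N=0$. Hence $b(k)^{2g}\le(\dim N_{(C_2+1)k})^2$, and we take $C_1=C_2+1$.
\end{proof}

\begin{thm}\label{thm:length}
Let $T$ be a link labelled by holonomic defects. Then $\iSk(M,T)$ has finite length as an equivariant $A$-module, and $\Sk(M,T)$ has finite length over the skein algebra of $\partial M$.
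\end{thm}

\begin{proof}
The surface $S$ lies in $\partial H$, and the axis of $H'$ can be pushed into $\partial H'$. So acting by a coloured rose amounts to attaching a colouring of a fixed graph in a collar of $\partial H$. By Remark \ref{rmk:collar} there is a constant $C_3$ such that every finite dimensional subobject $N\subset\iSk(M,T)$ satisfies
\[
F_jA\cdot N\subset F_{k_N+C_3j}\iSk(M,T)\qquad\text{for all }j,
\]
where only $k_N$ depends on $N$.

Consider a chain $0=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_t$ of equivariant submodules. Choose finite dimensional subobjects $N^i\subset L_i$ not contained in $L_{i-1}$, and let $N$ be their sum. Applying Lemma \ref{lem:bernstein} in each $L_i/L_{i-1}$ gives
\[
t\cdot b(k)^g\le\dim(F_{C_1k}A\cdot N)\le\dim F_{k_N+C_3C_1k}\iSk(M,T).
\]
Divide by $k^{gd}$ and let $k\to\infty$. By Theorem \ref{thm:growth} this bounds $t$ independently of the chain.

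Finally, the invariants $A^{\mathrm{inv}}$ form the skein algebra of $S$, which acts through that of $\partial M$. If $L\subset\Sk(M,T)$ is a submodule, then $(A\cdot L)^{\mathrm{inv}}=A^{\mathrm{inv}}\cdot L=L$ by semisimplicity. So $L\mapsto A\cdot L$ preserves strict inclusions, and the second claim follows from the first.
\end{proof}

\section{Quantum symmetric pairs}\label{sec:qsp}

\subsection{A criterion for holonomicity}
For objects $m,m'$ of a defect $\cM$, the \emph{internal hom} is
\[
\iHom(m,m')=\bigoplus_V\Hom(m\otimes V,m')\otimes V.
\]
Let $F_k$ be the sum of the terms with $|V|\le k$. For any $V\in\cA$, a morphism $f:m\otimes V\to m'$ and a vector $v\in V$ define an element $[f,v]$, subject to $[f\circ(\id\otimes\psi),v]=[f,\psi(v)]$ for morphisms $\psi$ of $\cA$. The rule
\[
[f',v']\cdot[f,v]=[f'\circ(f\otimes\id),\,v\otimes v']
\]
is an associative composition, and $F_j\cdot F_k\subset F_{j+k}$. We write $E_\cM=\iHom(\one_\cM,\one_\cM)$.

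\begin{thm}\label{thm:hol}
Let $\cM$ be a semisimple defect such that $E=E_\cM$ embeds in a division ring $Q$. Then $h_\cM(k)\le b(4k)$ for all $k$. Hence $\cM$ is holonomic and $c(\cM)\le4^d$.
\end{thm}

\begin{proof}
Let $W\in\cA$ have basis $(w_a)$, and let $(w^a)$ be the dual basis for the evaluation $\ev:W\otimes{}^*W\to\one$. Put
\[
\iota_a=[\id,w_a]\in\iHom(\one_\cM,\one_\cM\otimes W),\qquad
\pi_a=[\id\otimes\ev,w^a]\in\iHom(\one_\cM\otimes W,\one_\cM).
\]
Then $\pi_a\iota_b=\delta_{ab}$, and $\sum_a\iota_a\pi_a=\id$ by the zigzag identity. So $\iHom(\one_\cM,\one_\cM\otimes W)$ is a free right $E$-module of rank $\dim W$. It follows that
\[
\operatorname{rk}(m)=\dim_Q\big(\iHom(\one_\cM,m)\otimes_EQ\big)
\]
is additive in $m$ and satisfies $\operatorname{rk}(\one_\cM\otimes W)=\dim W$.

Let $\mathcal S_k$ be the set of isomorphism classes of simple summands of the objects $\one_\cM\otimes W$ with $|W|\le k$. Fix $m\in\mathcal S_k$. Composing with the inclusion and projection of $m$ gives elements
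\[
\iota_a\in F_k\iHom(\one_\cM,m),\qquad\pi_a\in F_k\iHom(m,\one_\cM),\qquad\sum_a\iota_a\pi_a=\id_m.
\]
The matrix $\epsilon=(\pi_a\iota_b)$ over $E$ is idempotent, and its rank over $Q$ is $\operatorname{rk}(m)$. Choose a set $I$ of rows that is a basis of its left row space, and a set $J$ of columns that is a basis of its right column space. Both have $\operatorname{rk}(m)$ elements.

An element $f\in\iHom(m,m)$ is determined by the matrix $\hat f=(\pi_af\iota_b)$. Since $\hat f=\epsilon\hat f\epsilon$, this matrix is determined by its $I\times J$ block. If $f\in F_k$, then its entries lie in $F_{3k}E$. Hence
\[
\dim F_k\iHom(m,m)\le\operatorname{rk}(m)^2\dim F_{3k}E.
\]
On the other hand, the map $(x_b)_{b\in J}\mapsto\sum_b\iota_bx_b$ from $E^J$ to $\iHom(\one_\cM,m)$ is injective, because the columns in $J$ are independent. Hence
\[
\operatorname{rk}(m)\dim F_{3k}E\le\dim F_{4k}\iHom(\one_\cM,m).
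\]

By semisimplicity and \eqref{eq:trace}, the space $\Tr_k(U)$ is spanned by the images of $\Hom(m\otimes U,m)$ for $m\in\mathcal S_k$. Moreover, $\dim\Hom(\one_\cM\otimes V,m)$ is the multiplicity of $m$ in $\one_\cM\otimes V$. Combining the two inequalities above, we find
\begin{align*}
h_\cM(k)&\le\sum_{m\in\mathcal S_k}\dim F_k\iHom(m,m)\\
&\le\sum_{|V|\le4k}\dim V\sum_{m\in\mathcal S_k}\operatorname{rk}(m)\dim\Hom(\one_\cM\otimes V,m)\\
&\le\sum_{|V|\le4k}\dim V\cdot\operatorname{rk}(\one_\cM\otimes V)=b(4k).\qedhere
\end{align*}
\end{proof}

\begin{cor}
Let $\cM$ be a semisimple defect with the fusion rules of $\Rep(K)$ for a reductive subgroup $K\subset G$, with $\one_\cM$ corresponding to the trivial representation. Then $\cM$ is holonomic.
\end{cor}

\begin{proof}
The sum $\sum_{m\in\mathcal S_k}\dim F_k\iHom(m,m)$ depends only on the fusion rules. Our bound for it uses neither $\kappa$ nor the assumption on $q$. So we may apply that bound to $\Rep(K)$ over $\Rep(G)$, where $E=\kk[G/K]$ is a commutative domain.
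\end{proof}

The categories obtained from the cyclotomic KZ equations have such fusion rules \cite{Enr07}. They provide defects for singular lines of any finite order.

\subsection{Coideal subalgebras}
Let $G$ be semisimple and simply connected. Let $\cB\subset U_q(\g)$ be a quantum symmetric pair coideal subalgebra that carries a universal $K$-matrix as in \cite{BK19,Kol20}, and let $K=G^\theta$ be the classical fixed point group. The twist of the $K$-matrix is a diagram automorphism of order at most two.

Let $\cM_\cB$ be the category of summands of restrictions to $\cB$ of objects of $\cA$, pointed by the trivial module. The $K$-matrix makes it a twisted braided module category \cite{Kol20}, and hence a defect. We consider two standard settings.
\begin{itemize}
\item[(G)] The parameter $q$ is an indeterminate over $\C$, and the parameters $(\mathbf c,\mathbf s)$ of $\cB$ are \emph{specialisable}: they are regular at $q=1$ and $c_i(1)=1$. This is the setting of \cite{CJR26}.
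\item[(U)] We have $\kk=\C$ and $0<q<1$, and $\cB$ is invariant under the compact $*$-structure. This is the setting of \cite{DNTY19}.
\end{itemize}

\begin{lem}\label{lem:ss}
In both settings $\cM_\cB$ is semisimple.
\end{lem}

\begin{proof}
It suffices to show that $\End_\cB(V)$ is semisimple for each $V\in\cA$. In setting (U) it is a finite dimensional $C^*$-algebra.

In setting (G) we use two known results. The algebra $\cB$ specialises to $U(\g^\theta)$ at $q=1$ \cite[\S10]{Kol14}. The space of $\cB$-invariants in $V_\lambda$ has the same dimension as the classical space of $K$-invariants \cite[\S3]{Let03}. By duality, the second result gives $\dim\End_\cB(V)=\dim\End_K(\overline V)$, where $\overline V$ is the classical limit of $V$.

Take the usual lattice in $V$ over the local ring at $q=1$. The $\cB$-endomorphisms preserving it form an order, whose reduction embeds in $\End_K(\overline V)$ by the first result. By dimension this embedding is an isomorphism. So the trace form of the order is non-degenerate at $q=1$, and hence generically. Thus $\End_\cB(V)$ is semisimple.
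\end{proof}

\begin{thm}\label{thm:qsp}
Let $M$ be closed, and label the $\ell$ components of $T$ by semisimple defects of the form $\cM_\cB$, for instance in setting (G) or (U). The pairs may vary from one component to another. Then
\[
\dim\Sk(M,T)\le4^{\ell d}\,C^{nd},
\]
where $C$ and $n$ depend only on $G$ and on the topology of $(M,T)$. In particular this holds for the orbifolds $[\widetilde M/\Z_2]$ of Example \ref{ex:orbifold}, with $\Z_2$ acting on $\cA$ by the twist.
\end{thm}

\begin{proof}
Send $[f,v]\in E_{\cM_\cB}$ to the matrix coefficient $x\mapsto f(xv)$. This is an anti-homomorphism to the quantized coordinate Hopf algebra of $G$, and it is injective by the Peter--Weyl decomposition. That algebra is a Noetherian domain \cite[Chapter I.8]{BG02}, so it embeds in a division ring. Hence so does $E_{\cM_\cB}$. Now apply Theorems \ref{thm:hol} and \ref{thm:closed}.
\end{proof}

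\begin{rmk}
In setting (G), the algebra $E_{\cM_\cB}$ has the same multiplicities as $\C[G/K]$, so $e_{\cM_\cB}(k)=O(k^{\dim G/K})$. If $T$ has $p$ arcs labelled by $\cM_\cB$, the exponent in Theorem \ref{thm:growth} is therefore $g\dim G+p\dim G/K$. This is half the dimension of the representation variety $G^{2g}\times(G/K)^{2p}$ of the once-punctured boundary orbifold. The case $g=0$, $p=2$ is the orbifold torus, which underlies the constructions of modules over double affine Hecke algebras in \cite{JM11,CJR26}.
\end{rmk}

\begin{thebibliography}{DNTY19}

\bibitem[BD25]{BD25} G.~Belletti and R.~Detcherry. An effective proof of finiteness for Kauffman bracket skein modules. Preprint, 2025.

\bibitem[Ber72]{Ber72} I.~N. Bernstein. The analytic continuation of generalized functions with respect to a parameter. {\em Funct. Anal. Appl.}, 6, 1972.

\bibitem[BFK03]{BFK03} D.~Bullock, C.~Frohman, and J.~Kania-Bartoszy\'nska. The Yang--Mills measure in the Kauffman bracket skein module. {\em Comment. Math. Helv.}, 78, 2003.

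\bibitem[BG02]{BG02} K.~A. Brown and K.~R. Goodearl. {\em Lectures on algebraic quantum groups}. Birkh\"auser, 2002.

\bibitem[BK19]{BK19} M.~Balagovi\'c and S.~Kolb. Universal K-matrix for quantum symmetric pairs. {\em J. Reine Angew. Math.}, 747, 2019.

\bibitem[Bro13]{Bro13} A.~Brochier. Cyclotomic associators and finite type invariants for tangles in the solid torus. {\em Algebr. Geom. Topol.}, 13, 2013.

\bibitem[CJR26]{CJR26} E.~Y.-Y. Chen, D.~Jordan, and I.~Romaidis. Skein theory, line defects, and quantum symmetric pairs. arXiv:2609.18902, 2026.

\bibitem[DNTY19]{DNTY19} K.~De~Commer, S.~Neshveyev, L.~Tuset, and M.~Yamashita. Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations. {\em Comm. Math. Phys.}, 367, 2019.

\bibitem[Enr07]{Enr07} B.~Enriquez. Quasi-reflection algebras and cyclotomic associators. {\em Selecta Math. (N.S.)}, 13, 2007.

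\bibitem[GJS23]{GJS23} S.~Gunningham, D.~Jordan, and P.~Safronov. The finiteness conjecture for skein modules. {\em Invent. Math.}, 232, 2023.

\bibitem[JM11]{JM11} D.~Jordan and X.~Ma. Quantum symmetric pairs and representations of double affine Hecke algebras of type $C^\vee C_n$. {\em Selecta Math. (N.S.)}, 17, 2011.

\bibitem[JR25]{JR25} D.~Jordan and I.~Romaidis. Finiteness and holonomicity of skein modules. Preprint, 2025.

\bibitem[Kol14]{Kol14} S.~Kolb. Quantum symmetric Kac--Moody pairs. {\em Adv. Math.}, 267, 2014.

\bibitem[Kol20]{Kol20} S.~Kolb. Braided module categories via quantum symmetric pairs. {\em Proc. Lond. Math. Soc.}, 121, 2020.

\bibitem[Let03]{Let03} G.~Letzter. Quantum symmetric pairs and their zonal spherical functions. {\em Transform. Groups}, 8, 2003.

\bibitem[Rob95]{Rob95} J.~Roberts. Skein theory and Turaev--Viro invariants. {\em Topology}, 34, 1995.

\bibitem[Wee19]{Wee19} T.~A.~N. Weelinck. A topological origin of quantum symmetric pairs. {\em Selecta Math. (N.S.)}, 25, 2019.

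\bibitem[Wee20]{Wee20} T.~A.~N. Weelinck. Equivariant factorization homology of global quotient orbifolds. {\em Adv. Math.}, 366, 2020.

\end{thebibliography}
\end{document}
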